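\documentclass[a4paper,reqno,11pt]{amsart}

\usepackage[margin=2.5cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm}
\usepackage{enumitem}
\setlist[enumerate]{label=(\roman*)}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\XX}{\mathcal{X}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\Zp}{\ZZ_p}
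\newcommand{\Qp}{\QQ_p}
\newcommand{\Cp}{\CC_p}
\newcommand{\Qpb}{\overline{\QQ}_p}
\newcommand{\Kb}{\overline{K}}
\newcommand{\kb}{\bar{k}}
\newcommand{\Xb}{\overline{X}}
\newcommand{\Yb}{\overline{Y}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Card}{\operatorname{Card}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\HT}{\operatorname{HT}}

\title[Galois-stable quotients and Deligne-Mumford curves]{Galois-stable quotients of fundamental groups\\ and Deligne-Mumford curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 14H30, 14A20; Secondary: 14G32, 20E18, 14F30}
\keywords{Anabelian geometry; Deligne-Mumford curves; profinite $F$-groups; homology growth; Alexander module; geometric Sen theory}

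\begin{document}

\begin{abstract}
We prove an existence theorem in anabelian geometry. Let $X$ be a smooth quasi-projective variety over a finitely generated field of characteristic zero. Every Galois-stable quotient of its geometric fundamental group that is abstractly a hyperbolic profinite $F$-group, or is virtually one, comes from a morphism to a unique hyperbolic Deligne-Mumford curve. The target curve, which is part of the data in Mochizuki's theorem on open homomorphisms, is thus produced by the group. This characterizes the fundamental groups of hyperbolic Deligne-Mumford curves among the extensions of the absolute Galois group by such groups. More generally, a Galois-stable quotient whose first Betti numbers grow linearly has the first cohomology of a tower of curves, and it is itself geometric if it is pro-$p$. The proof rests on a $p$-adic bound for the number of zeros of differential forms.
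\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

This paper constructs Deligne-Mumford curves out of profinite groups with a Galois action. The geometric fundamental group of a hyperbolic curve of large genus has a great many quotients that are free groups, surface groups or Fenchel groups, and almost none of them is related to a morphism of curves. We show that over a finitely generated field of characteristic zero, the Galois action singles out exactly the geometric ones.

It follows that \textbf{(a)}~in the Hom-form of the Grothendieck conjecture the target need not be assumed to exist, \textbf{(b)}~the fundamental groups of hyperbolic Deligne-Mumford curves can be recognized among the quotients of fundamental groups of varieties by their geometric part alone, and \textbf{(c)}~for pro-$p$ quotients, a growth condition on first Betti numbers already forces the presence of a curve.

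\subsection{An existence problem in anabelian geometry}

For $\XX$ a geometrically connected variety or stack over a field $K$, the étale fundamental group $\Pi_\XX$ is an extension of $G_K$ by the geometric fundamental group $\Delta_\XX$. A \emph{Galois-stable quotient} of $\Delta_\XX$ is a quotient $Q=\Delta_\XX/N$ by a closed subgroup $N$ that is normal in $\Pi_\XX$. Writing $\Pi_Q=\Pi_\XX/N$, it fits into an exact sequence
\[
1\longrightarrow Q\longrightarrow \Pi_Q\longrightarrow G_K\longrightarrow 1.
\]

After the work of Nakamura \cite{Nak90} and Tamagawa \cite{Tam97} on isomorphisms, Mochizuki proved that for a smooth variety $X$ and a hyperbolic curve $Y$ over a sub-$p$-adic field, every open homomorphism $\Pi_X\to\Pi_Y$ over $G_K$ comes from a dominant morphism -- see \cite{Moc99} Theorem~A. Collas, Philip and Yamaguchi have recently shown that a hyperbolic Deligne-Mumford curve over a number field is determined by its fundamental group, and have developed for this purpose the theory of profinite $F$-groups, which are the geometric fundamental groups of stacky curves \cite{CPY26}. For hyperbolic curves not of type $(1,1)$, the geometrically metabelian quotient is now known to suffice \cite{Yam26}.

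Each of these results starts from groups that are already known to come from curves. We ask instead when $\Pi_Q$ comes from a curve.

\subsubsection{}
The obvious necessary condition turns out to be sufficient -- see Theorem~\ref{thm:DM}, which also contains the pro-$p$ and prosolvable versions, and Corollary~\ref{cor:image}. Our convention on uniformizable stacks, which include smooth quasi-projective varieties and the moduli stacks $\mathcal{M}_{g,r}$, is given at the end of this introduction.

\begin{theorem}\label{thm:A}
Let $\XX$ be a uniformizable stack over a field $K$ finitely generated over $\QQ$, and let $Q$ be a Galois-stable quotient of $\Delta_\XX$. Assume that an open subgroup of $Q$ is isomorphic to a hyperbolic profinite $F$-group. Then there are a hyperbolic Deligne-Mumford curve $\YY$ over $K$ and a dominant morphism $\XX\to\YY$, unique up to isomorphism, that identify
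\[
\Pi_\XX\twoheadrightarrow\Pi_Q\quad\text{with}\quad\Pi_\XX\to\Pi_\YY .
\]
The curve $\YY$ is a stacky curve if $Q$ is an $F$-group, and a scheme if $Q$ is torsion-free.

In particular, an extension of $G_K$ by a hyperbolic profinite $F$-group is the fundamental group of a stacky curve if and only if it is a quotient, over $G_K$, of the fundamental group of a smooth quasi-projective variety.
\end{theorem}

No assumption is made on the cuspidal inertia groups, on the weights, or on the Galois action on $Q$. Mochizuki's theorem applies to the quotient $\Pi_Q$ only once one knows a curve with this fundamental group. To our knowledge, Theorem~\ref{thm:A} is new already when $\XX$ is a projective curve over $\QQ$ and $Q$ is a profinite surface group.

\subsubsection{}
Over $\CC$, the theorem of Siu and Beauville \cite{Siu87,Bea91} produces a fibration over a curve from a surjection of a Kähler group onto a surface group. We refer to \cite{Ara97} for quasi-projective varieties, and to \cite{vDdB21} \S~1, \cite{HLPSV25} and \cite{Cat25} for pro-$\ell$ and profinite versions. In that setting, a surjection in general only \emph{factors through} the fundamental group of a curve, a statement which is empty when $\XX$ is itself a curve. This one-dimensional case is the heart of Theorem~\ref{thm:A}, and it is of an arithmetic nature.

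\subsection{Large quotients and towers of curves}

For a prime $p$ and a topologically finitely generated profinite group $Q$, put $b(Q)=\dim H^1(Q,\Qp)$ and
\[
\beta_p(Q)=\liminf_{U}\ \frac{b(U)}{[Q:U]},
\]
where $U$ runs over the directed set of open normal subgroups of $Q$. In view of Lück's approximation theorem \cite{Luc94}, this is a substitute for the first $L^2$-Betti number. For a hyperbolic profinite $F$-group it is the opposite of the Euler characteristic.

\subsubsection{}
Gromov proved that a Kähler group with positive first $L^2$-Betti number is commensurable with a surface group \cite{Gro89}. We deduce Theorem~\ref{thm:A} from an arithmetic counterpart of this result, which applies to all Galois-stable quotients -- see Theorem~\ref{thm:tower}.

\begin{theorem}\label{thm:B}
Let $\XX$ and $K$ be as above, and let $Q$ be a Galois-stable quotient of $\Delta_\XX$ with $\beta_p(Q)>0$. Then for every sufficiently small open normal subgroup $U$ of $Q$, the corresponding cover $\XX_U$ of $\XX_{\Kb}$ admits a dominant morphism $f_U\colon\XX_U\to Y_U$ to a hyperbolic curve such that
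\[
H^1(U,\Qp)=f_U^*\,H^1(Y_U,\Qp)\quad\text{in } H^1(\XX_U,\Qp).
\]
\end{theorem}

\subsubsection{}
This puts strong restrictions on the Galois-stable quotients $Q$:
\begin{enumerate}
\item The number $\beta_p(Q)$ is rational. If $Q$ has no non-trivial finite normal subgroup, it is either zero or at least $1/42$ -- see Theorem~\ref{thm:tower}.
\item If $Q$ is pro-$p$ and $\beta_p(Q)>0$, then $Q$ is the pro-$p$ geometric fundamental group of a Deligne-Mumford curve dominated by $\XX$. This applies as soon as $Q$ has a pro-$p$ presentation with at least two more generators than relations -- see Corollary~\ref{cor:prop}.
\item If $\XX$ is proper, then $Q$ is never a non-abelian free profinite or free pro-$p$ group -- see Corollary~\ref{cor:free}.
\end{enumerate}

\subsection{Zeros of differential forms and Alexander modules}

The main step is local. For a curve $X$ over a $p$-adic field, Hodge-Tate theory attaches to a Galois-stable quotient $Q$ of $\Delta_X$ a space $W$ of logarithmic differential forms. The idea of studying the linear system $W$ is Mochizuki's \cite{Moc99}. He shows, by using the geometry of the target, that it maps $X$ to the canonical model of the given target curve. In the absence of a target, we bound its degree instead.

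\subsubsection{}
Let $a(Q)$ be the dimension of $H^1(Q,\chi)$ for a generic $p$-adic character $\chi$, as in Section~\ref{sub:alex}. It only depends on the maximal $2$-step solvable quotient of $Q$. The following is Theorem~\ref{thm:degree}.

\begin{theorem}\label{thm:C}
If $\dim W>b(Q)-a(Q)$, then on the smallest curve to which the forms of $W$ descend, the moving part of $W$ has degree at most $b(Q)-1$.
\end{theorem}

In Section~\ref{sec:global} this bound places $W$ in the extremal case of Clifford's theorem, and so forces it to be the complete canonical system of a curve.

\subsubsection{}
Over $\CC$, the cohomology of a curve twisted by a $1$-form $\theta$ is concentrated at the zeros of $\theta$, a principle that underlies the generic vanishing theorem of \cite{GL87} and the use of Lefschetz thimbles. We attach a $p$-adic ``thimble'' to each zero of $\theta\in W$. It is an element of the Alexander module of $Q$, obtained from the Higgs field of the $p$-adic Simpson correspondence \cite{Fal05} in the form given by Pan \cite{Pan22} and Rodríguez Camargo \cite{RC22}. The Galois action forces the coefficients of a minimal linear relation between thimbles to be exponentials $\exp(ct)$, where $c$ plays the role of an integral of $\theta$ between two zeros in the sense of Fontaine \cite{Fon82}. Analytic continuation over the space of characters then forces $c$ to be a period, which cannot happen for a general $\theta$.

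\subsubsection{}
Theorem~\ref{thm:A} fails for non-hyperbolic quotients, and it fails over $p$-adic fields -- see Section~\ref{subsub:limits}. Our results concern targets of dimension one, and they do not settle the anabelian conjecture for $\mathcal{M}_{g,r}$ that motivates \cite{CPY26}.

\bigskip

{\footnotesize
\noindent\emph{Notations}. A \emph{uniformizable stack} is a smooth geometrically connected Deligne-Mumford stack that has a finite étale cover by a quasi-projective scheme. Deligne-Mumford curves are smooth, separated and geometrically connected, and stacky curves are those with trivial generic inertia. For hyperbolicity and for profinite $F$-groups we follow \cite{CPY26}. The smooth compactification of a smooth curve $X$ is $\Xb$, the points of $\Xb\setminus X$ are the cusps, and a logarithmic form is a $1$-form on $X$ with at most simple poles at the cusps. Cohomology is continuous cohomology for profinite groups, and geometric étale cohomology for varieties and stacks. The coefficients are $\Qp$ when omitted, and $|p|=1/p$. For $U$ open in a quotient $Q$ of $\Delta_\XX$, the corresponding connected cover of $\XX_{\Kb}$ is $\XX_U$, so that $H^1(U)\subset H^1(\XX_U)$.\par}

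\section{Hodge-Tate properties of Alexander modules}\label{sec:local}

After some reminders on Alexander modules and on the Hodge-Tate map, we construct the thimbles in Proposition~\ref{prop:thimble} and study their linear relations in Proposition~\ref{prop:relation}. This leads to the degree bound of Theorem~\ref{thm:degree}, which is the input for Section~\ref{sec:global}.

\subsection{Alexander modules and differential forms}\label{sub:alex}

\subsubsection{}
Let $Q$ be a topologically finitely generated profinite group with $b=b(Q)\geq1$. Let $T\simeq\Zp^b$ be its maximal torsion-free abelian pro-$p$ quotient, written additively. Put $\Lambda=\Zp[[T]]$, with augmentation ideal $I$, and write $[g]\in\Lambda^\times$ for the image of an element $g$ of $Q$ or of $T$.

\begin{definition}
The \emph{Alexander module} of $Q$ is $E=\Lambda\otimes_{\Zp[[Q]]}I_Q$, where $I_Q$ is the augmentation ideal of $\Zp[[Q]]$. We put $a(Q)=\rank_\Lambda E-1$.
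\end{definition}

The $\Lambda$-module $E$ is finitely generated, and $\xi(g)=1\otimes(g-1)$ is the universal continuous cocycle $Q\to E$. There is a $\Lambda$-linear map $\partial\colon E\to\Lambda$ with $\partial\xi(g)=[g]-1$, and $(E/IE)\otimes\Qp=T\otimes\Qp$. In particular $a(Q)\leq b-1$. For a non-trivial character $\chi\colon T\to\Qpb^\times$, the fiber of $E$ at $\chi$ is dual to the space of cocycles, so it has dimension $\dim H^1(Q,\chi)+1$. The following lemma is standard.

\begin{lemma}\label{lem:growth}
A non-zero element of $\Lambda$ vanishes at $O(p^{j(b-1)})$ of the $p^{jb}$ characters of $T/p^jT$. If $Q_j<Q$ is the preimage of $p^jT$, then $b(Q_j)/[Q:Q_j]$ tends to $a(Q)$.
\end{lemma}

\begin{proof}
Write $\Lambda=\Zp[[s_1,\dots,s_b]]$, with $1+s_i$ running over a basis of $T$. We may assume that the element $f$ is not divisible by $p$. The number of its zeros is the $\Zp$-rank of $\Zp[T/p^jT]/(f)$. It is thus at most the length of $\FF_p[[s_1,\dots,s_b]]/(f,s_1^{p^j},\dots,s_b^{p^j})$, which is $O(p^{j(b-1)})$ by Hilbert-Samuel theory.

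Next, $b(Q_j)$ is the sum of $\dim H^1(Q,\chi)$ over the characters of $T/p^jT$. These dimensions are bounded, and they are equal to $a(Q)$ away from the zeros of a fixed non-zero element of $\Lambda$.
\end{proof}

\subsubsection{}\label{subsub:HT}
In the rest of Section~\ref{sec:local}, $k$ is a finite extension of $\Qp$ with cyclotomic character $\varepsilon$, the curve $X$ is smooth and geometrically connected over $k$, and $Q$ is a Galois-stable quotient of $\Delta_X$. We fix a generator of $\Zp(1)$. The Hodge-Tate map
\[
\HT\colon H^1(X)\otimes\Cp\longrightarrow H^0(\Xb,\Omega^1(\log))\otimes_k\Cp(-1)
\]
is $G_k$-equivariant and surjective, with kernel $H^1(\Xb,\mathcal{O})\otimes_k\Cp$. It is functorial in $X$, and the value of a class $\eta$ on the inertia generator of a cusp is, up to sign, the residue of $\HT(\eta)$ -- see \cite{Tat67} and \cite{DLLZ23}.

The subrepresentation $H^1(Q)$ is Hodge-Tate, so that $\HT(H^1(Q)\otimes\Cp)=W\otimes_k\Cp(-1)$ for a $k$-space $W=W(Q)$ of logarithmic forms. Its formation commutes with finite extensions of $k$, and $\HT$ gives an identification
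\begin{equation}\label{eq:W}
W=\{\theta\in\Hom(T,\Cp)\mid \theta(\sigma\gamma)=\varepsilon(\sigma)\,\sigma(\theta(\gamma))\text{ for }\sigma\in G_k,\ \gamma\in T\}.
\end{equation}
Put $H^1_!(Q)=H^1(Q)\cap H^1(\Xb)$. Over a finite extension of $k$, the quotient $H^1(Q)/H^1_!(Q)$ embeds by the residues into a sum of copies of $\Qp(-1)$. Hence the space of forms $W_!$ attached to $H^1_!(Q)$ is the space of holomorphic forms in $W$, and
\begin{equation}\label{eq:rho}
\dim W-\dim W_!=\dim H^1(Q)-\dim H^1_!(Q).
\end{equation}

\subsubsection{}\label{subsub:FW}
Assume that $\dim W\geq2$, and fix $\omega_0\neq0$ in $W$. Let $F_W\subset\kb(X)$ be the field generated over $\kb$ by the ratios $\omega/\omega_0$, for $\omega\in W$, and by their successive images under the derivation $u\mapsto du/\omega_0$. For a non-constant $u\in F_W$ one has $\omega_0=du/(du/\omega_0)$. It follows that $F_W$ is \emph{the smallest subfield over which all the forms of $W$ are defined}.

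We denote by $\Yb_W$ the smooth proper curve with function field $F_W$. After removal of its fixed part, $W$ is a base-point-free linear system on $\Yb_W$, whose degree we denote by $d(W)$.

\subsection{Thimbles at the zeros of a differential form}

\subsubsection{}
Let $x\in X(k)$. Choose a local parameter $z\in k(X)$ at $x$, and a compatible system of points above $x$ in the covers $X_U$. The stabilizer of this system is the image of a section $s_x\colon G_k\to\Pi_Q$. We call a continuous $\Qp$-Banach representation $M$ of $Q$ \emph{small} if an open subgroup of $Q$ preserves a bounded open lattice $M^\circ$ and acts trivially on $M^\circ/p$. We use geometric Sen theory in the following form.

\begin{theorem}[Pan, Rodríguez Camargo]\label{thm:Sen}
Each small representation $M$ has a continuous $\Cp$-linear endomorphism $\varphi_M$ of $M\hot\Cp$ with the following properties.
\begin{enumerate}
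\item It is functorial for continuous $Q$-equivariant linear maps.
\item If the action of $Q$ extends continuously to $\Pi_Q$, then $s_x(\sigma)\,\varphi_M\,s_x(\sigma)^{-1}=\varepsilon(\sigma)\varphi_M$ for the diagonal action of $s_x(\sigma)$ on $M\hot\Cp$.
\item There is a vector $v_x\in T\otimes\Cp$ such that, whenever $Q$ acts on $M$ through $T$, the operator $\varphi_M$ is the derivative of the action along $v_x$. Up to a non-zero constant, $\eta(v_x)=(\HT(\eta)/dz)(x)$ for all $\eta\in\Hom(T,\Cp)$.
\end{enumerate}
\end{theorem}

Indeed, $M$ defines a relative locally analytic sheaf $\mathcal{F}=M\hot\widehat{\mathcal{O}}$ on the pro-étale site of $X_{\Cp}^{\rm an}$, and $\varphi_M$ is the fiber of its geometric Sen operator $\mathcal{F}\to\mathcal{F}\otimes\Omega^1(-1)$ at the chosen point. Properties (i) and (ii) are \cite{RC22} Theorem~1.0.3~(1) and (4). The first part of (iii) is Theorem~1.0.4 ibid. -- see also \cite{Pan22} Theorem~3.1.2. The second part is Theorem~1.0.3~(2) ibid. for the extension of $\Qp$ by $\Qp$ defined by a class $\eta\in H^1(Q)$, since $\HT(\eta)$ is the image of $\eta$ in $R^1\nu_*\widehat{\mathcal{O}}=\Omega^1(-1)$.

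The formula in (iii) defines a vector $v_x$ up to a scalar for every $x\in X(\Cp)$, and this vector depends algebraically on $x$.

\subsubsection{}
Fix $\theta\neq0$ in $W$. For $\gamma\in T$ put
\[
\ee(\gamma)=\exp(\theta(\gamma)t)\in\Cp[[t]].
\]
Let $G_k$ act semilinearly on $\Cp((t))$ by $\sigma(t)=\varepsilon(\sigma)t$. By Eq.~\eqref{eq:W}, the homomorphism $\Lambda\to\Cp[[t]]$ given by $[\gamma]\mapsto\ee(\gamma)$ is $G_k$-equivariant. We put $E_\theta=E\otimes_\Lambda\Cp[[t]]$.

Fix also a section $s_0$ of $\Pi_Q\to G_k$. Through $s_0$, the group $G_k$ acts on $Q$, and hence semilinearly on $E$ and on $E_\theta$. The image of $s_x(\sigma)s_0(\sigma)^{-1}$ in $T$ is the Kummer cocycle $\kappa_x(\sigma)$ of $x$.

Let $\gamma_1,\dots,\gamma_b$ be a basis of $T$, and for $n\geq1$ put $r_n=p^{n-2}/\max_i|\theta(\gamma_i)|$. Let $R_n\subset\Cp[[t]]$ be the Tate algebra of the disc $|t|\leq r_n$, and let $L_n$ be its fraction field. Since $\ee(\gamma)^{p^n}\in R_n$, the field
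\[
L_n'=L_n\bigl(\ee(\gamma):\gamma\in T\bigr)\subset\Cp((t))
\]
is a finite Kummer extension of $L_n$.

\begin{proposition}\label{prop:thimble}
For each zero $x\in X(k)$ of $\theta$ there is an element $\delta_x\in E_\theta$, the \emph{thimble} at $x$, such that:
\begin{enumerate}
\item the image of $\delta_x$ in $E_\theta/tE_\theta=T\otimes\Cp$ is $v_x$;
\item $\partial\delta_x=0$;
\item $\sigma(\delta_x)=\varepsilon(\sigma)\,\ee(-\kappa_x(\sigma))\,\delta_x$ for $\sigma\in G_k$;
\item the image of $\delta_x$ in $E\otimes_\Lambda\Cp((t))$ lies in $E\otimes_\Lambda L_n'$ for every $n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $B_n$ be the affinoid algebra of the space of characters $\chi$ of $T$ with $|\chi(\gamma)^{p^n}-1|\leq|p^2|$ for all $\gamma$. Explicitly,
\[
B_n=\Qp\langle y_1,\dots,y_b\rangle[z_1,\dots,z_b]\big/\bigl(z_i^{p^n}-\exp(p^2y_i)\bigr),
\]
which is a $\Lambda$-algebra by $[\gamma_i]\mapsto z_i$, with a compatible continuous action of $G_k$. Define
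\[
\tau_n\colon B_n\hot\Cp\longrightarrow\Cp[[t]],\qquad y_i\mapsto p^{n-2}\theta(\gamma_i)t,\quad z_i\mapsto\ee(\gamma_i).
\]
This is the Taylor expansion at the trivial character in the direction $\theta$. It is thus $G_k$-equivariant and compatible with the restriction maps $B_{n+1}\to B_n$. Its image lies in $L_n'$.

The finite $B_n$-module $E_n=E\otimes_\Lambda B_n$ is a Banach space. Let $\Pi_Q=Q\rtimes s_0(G_k)$ act on $M_n=E_n\oplus\Qp$ by
\[
g\cdot(e,\lambda)=([g]e+\lambda\,\xi(g),\lambda),\qquad s_0(\sigma)\cdot(e,\lambda)=(\sigma e,\lambda).
\]
The representations $B_n$ and $M_n$ of $Q$ are small, because $g\mapsto[g]\in B_n$ and $g\mapsto\xi(g)\in E_n$ are continuous. By Theorem~\ref{thm:Sen}~(iii), $\varphi_{B_n}$ is the multiplication by the element $h$ that is the value at $v_x$ of the $\Cp$-linear extension of $\gamma\mapsto\log[\gamma]$. Since $x$ is a zero of $\theta$, we have
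\[
\tau_n(h)=\theta(v_x)t=0.
\]

We now use functoriality. The maps $B_n\to E_n\subset M_n$ given by the elements of $E_n$ show that $\varphi_{M_n}$ acts on $E_n\hot\Cp$ as the multiplication by $h$. The projection $M_n\to\Qp$ shows that $\varphi_{M_n}(0,1)=(A_n,0)$ for some $A_n\in E\otimes_\Lambda(B_n\hot\Cp)$. The maps $M_{n+1}\to M_n$ show that
\[
\delta_x\coloneqq(1\otimes\tau_n)(A_n)
\]
does not depend on $n$, which gives (iv). Evaluation at the trivial character is a map $M_n\to(T\otimes\Qp)\oplus\Qp$ to a representation of $T$, which gives (i). The map $M_n\to B_n$ that sends $(e,\lambda)$ to $\partial e+\lambda$ is $Q$-equivariant, so $\partial A_n=h$, which gives (ii).

Finally, write $s_x(\sigma)^{-1}(0,1)=(e_\sigma,1)$. Theorem~\ref{thm:Sen}~(ii), applied to the vector $(0,1)$, reads
\[
[\kappa_x(\sigma)]\,\sigma(he_\sigma+A_n)=\varepsilon(\sigma)A_n .
\]
Applying $\tau_n$ gives (iii).
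\end{proof}

\subsubsection{}
Properties (iii) and (iv) together leave very few possibilities for a linear relation.

\begin{proposition}\label{prop:relation}
Let $x_1,\dots,x_d\in X(k)$ be zeros of $\theta$ whose thimbles are non-zero and linearly dependent in $E\otimes_\Lambda\Cp((t))$. Then for some $i\neq j$, the cocycle $\kappa_{x_i}-\kappa_{x_j}$ becomes a coboundary in $T/\ker\theta$.
\end{proposition}

Note that $\ker\theta$ is $G_k$-stable by Eq.~\eqref{eq:W}.

\begin{proof}
After renumbering, take a relation $\delta_{x_1}+f_2\delta_{x_2}+\dots+f_m\delta_{x_m}=0$ with $m$ minimal. Then $m\geq2$, and the coefficients are non-zero and unique. Put $f=f_2$ and $\kappa=\kappa_{x_2}-\kappa_{x_1}$. By uniqueness, Proposition~\ref{prop:thimble}~(iii) and (iv) give
\begin{equation}\label{eq:f}
\sigma(f)=\ee(\kappa(\sigma))f\ \text{ for }\sigma\in G_k,\qquad f\in L_n'\ \text{ for }n\geq1.
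\end{equation}

By Tate's theorem, $\Cp(j)^{G_k}=0$ for $j\neq0$ -- see \cite{Tat67} \S~3.3. The leading coefficient in Eq.~\eqref{eq:f} thus shows that $f$ has order zero at $t=0$. The series $u=tf'/f$ satisfies $\sigma(u)=u+\theta(\kappa(\sigma))t$, so for the same reason $u=ct$ for some $c\in\Cp$. Therefore
\begin{equation}\label{eq:c}
f=f(0)\exp(ct),\qquad \varepsilon(\sigma)\sigma(c)-c=\theta(\kappa(\sigma)).
\end{equation}

We claim that $c\in\theta(T)$. The derivation $d/dt$ preserves $L_n$ and $L_n'$, so it commutes with every $\tau\in\Gal(L_n'/L_n)$. As $f'=cf$, the quotient $\tau(f)/f$ is a constant, and $\tau\mapsto\tau(f)/f$ is a character. By Kummer theory there is a $\gamma\in T$ such that $f_0=f/\ee(\gamma)$ lies in $L_n$. The logarithmic derivative of $f_0$ is constant, so $f_0$ has no zero and no pole on the disc $|t|\leq r_n$. Hence $\exp((c-\theta(\gamma))t)$ lies in $R_n$, and $|c-\theta(\gamma)|\leq1/r_n$. Since $r_n\to\infty$ and $\theta(T)$ is compact, the claim follows.

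Write $c=\theta(\gamma)$. Then Eqs.~\eqref{eq:W} and \eqref{eq:c} give $\theta(\kappa(\sigma))=\theta(\sigma\gamma-\gamma)$.
\end{proof}

\subsection{A bound for the number of zeros}

\subsubsection{}
We first check that the thimbles of a general form are not torsion. The module $E_\theta$ is defined for every $\theta$ in $W_{\Cp}=W\otimes_k\Cp$. Let $N_\theta\subset T\otimes\Cp$ be the image of its torsion submodule. By the structure of finite $\Cp[[t]]$-modules,
\begin{equation}\label{eq:N}
\dim N_\theta=b-\rank E_\theta\leq b-a(Q)-1.
\end{equation}
Let $X^\circ\subset X$ be the complement of the common zeros of $W$.

\begin{lemma}\label{lem:nontorsion}
Assume that $\dim W>b-a(Q)$. Then for $\theta$ in a dense Zariski open subset of $W_{\Cp}$, every zero $x\in X^\circ(\Cp)$ of $\theta$ satisfies $v_x\notin N_\theta$.
\end{lemma}

\begin{proof}
The space $N_\theta$ depends algebraically on $\theta$ over a dense open subset $W'\subset W_{\Cp}$. Indeed, a presentation matrix of $E$ gives a presentation matrix of $E_\theta$ whose entries are power series in $t$ with coefficients polynomial in $\theta$. Take a maximal set of generically independent columns, and write their exterior product as $t^\nu(P(\theta)+O(t))$ with $P\neq0$. Where $P(\theta)\neq0$, it is the Plücker vector of the reduction modulo $t$ of the saturation of the module of relations. This reduction is the preimage of $N_\theta$.

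Put $w=\dim W\geq2$. The variety of pairs $(x,\theta)\in X^\circ\times W'$ with $\theta(x)=0$ is open in a vector bundle over $X^\circ$, so it is irreducible of dimension $w$. The condition $v_x\in N_\theta$ defines a closed subset of it. If this is a proper subset, then it does not dominate $W'$ and we are done.

Otherwise, take a general $\theta$. By Bertini's theorem, the moving part of its divisor on $\Xb$ is reduced and lies in $X^\circ$. A form of $W_{\Cp}$ that vanishes at all these points is then a multiple of $\theta$. The corresponding vectors $v_x$ thus span a space of dimension at least $w-1$, and they lie in $N_\theta$. This contradicts Eq.~\eqref{eq:N}.
\end{proof}

\subsubsection{}\label{subsub:BK}
Let $T_0\subset T$ be the common kernel of the elements of $W$, and put $V=(T/T_0)\otimes\Qp$.

\begin{lemma}\label{lem:kernel}
If $[k:\Qp]>b$, then the $\theta$ with $\ker\theta=T_0$ are $p$-adically dense in $W$.
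\end{lemma}

\begin{proof}
We show that the other forms have Haar measure zero in every ball of $W$. Let $S$ be the compact set of elements of $T/T_0$ that are not divisible by $p$. For $\gamma\in S$, the norm of the $k$-linear map $\theta\mapsto\theta(\gamma)$ is bounded below by a positive constant. Choose at most $p^{jb}$ representatives of $S$ modulo $p^j$. If $\theta$ lies in the given ball and $\ker\theta\neq T_0$, then $|\theta(\gamma)|=O(p^{-j})$ for one of these representatives. For each of them, this condition defines a set of measure $O(p^{-j[k:\Qp]})$. The total measure tends to zero as $j$ grows.
\end{proof}

The representation $V$ is a quotient of the rational Tate module of the generalized Jacobian $J$ of $X$, and $D_{\rm dR}(V)/\mathrm{Fil}^0=W^\vee$ as a quotient of $\operatorname{Lie}J$. We recall two facts on the Bloch-Kato exponential $\exp_V\colon W^\vee\to H^1(G_k,V)$, for which we may assume that $J$ has semistable reduction -- see \cite{BK90} Corollary~3.8.4 and Examples~3.10.1, 3.11.
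\begin{enumerate}
\item It is $\Qp$-linear. Its kernel is a quotient of $D_{\rm cris}(V)^{\varphi=1}$, and so has dimension at most $b$ over $\Qp$.
\item For $x,y\in X(k)$ sufficiently close to each other, the class of $\kappa_x-\kappa_y$ in $H^1(G_k,V)$ is the image under $\exp_V$ of the linear form $\omega\mapsto\int_y^x\omega$.
\end{enumerate}

\subsubsection{}
We can now prove the main result of this section.

\begin{theorem}\label{thm:degree}
Let $X$ be a smooth geometrically connected curve over a finite extension of $\Qp$, and let $Q$ be a Galois-stable quotient of $\Delta_X$ with space of forms $W$. If $\dim W>b(Q)-a(Q)$, then $d(W)\leq b(Q)-1$.
\end{theorem}

\begin{proof}
Put $d=d(W)$ and assume that $d\geq b$. Take a general $\theta_0\in W$. It has $d$ distinct simple zeros on $\Yb_W$ outside any given finite set. We can thus choose above them points $x_1,\dots,x_d\in X^\circ$ that are simple zeros of $\theta_0$ on $X$. Enlarge $k$ so that these points are rational, $J$ has semistable reduction, and $[k:\Qp]>b$.

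By the implicit function theorem, the $x_i$ extend to $k$-analytic families of zeros $x_i\colon\cU\to X^\circ(k)$ on a ball $\cU\subset W$ around $\theta_0$. These maps are submersions, because $W$ has no common zero on $X^\circ$. After shrinking $\cU$, we may assume that for every $\theta\in\cU$ the points $x_i(\theta)$ have distinct images in $\Yb_W$, and that Lemma~\ref{lem:nontorsion} applies to $\theta$.

\medskip

Let $\theta\in\cU$. By Lemma~\ref{lem:nontorsion} and Proposition~\ref{prop:thimble}~(i), the $d$ thimbles $\delta_{x_i(\theta)}$ are non-zero in $E\otimes_\Lambda\Cp((t))$. This space has dimension at most $b$, and the thimbles lie in the kernel of the non-zero linear form $\partial$. They are thus linearly dependent. By Proposition~\ref{prop:relation} and Lemma~\ref{lem:kernel}, the finitely many closed sets
\[
\{\theta\in\cU\mid \kappa_{x_i(\theta)}=\kappa_{x_j(\theta)}\text{ in }H^1(G_k,V)\},\qquad i\neq j,
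\]
have a dense union. One of them therefore contains a ball $\cU'$, which we may take as small as we like. Fix $\theta_1\in\cU'$. By Section~\ref{subsub:BK}~(ii), the $k$-analytic map
\[
\cU'\longrightarrow W^\vee,\qquad\theta\longmapsto\Bigl(\omega\mapsto\int_{x_i(\theta_1)}^{x_i(\theta)}\omega-\int_{x_j(\theta_1)}^{x_j(\theta)}\omega\Bigr)
\]
takes its values in $\ker\exp_V$. Its differential is $k$-linear, while $\ker\exp_V$ contains no $k$-line since $[k:\Qp]>b$. The differential thus vanishes, which means that
\[
x_i^*\omega=x_j^*\omega\ \text{ on }\cU',\quad\text{for all }\omega\in W.
\]

The functions $u\in k(X)$ with $u\circ x_i=u\circ x_j$ on $\cU'$ form a field. By the last equation, this field contains the ratios $\omega/\omega_0$ and is stable under $u\mapsto du/\omega_0$. It thus contains a set of generators of $F_W$. Since $x_i$ and $x_j$ are submersions, $x_i(\theta)$ and $x_j(\theta)$ have the same image in $\Yb_W$ for a general $\theta\in\cU'$. This is a contradiction.
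\end{proof}

\section{Anabelian properties of Galois-stable quotients}\label{sec:global}

From now on, $K$ is finitely generated over $\QQ$, the stack $\XX$ is uniformizable over $K$, and $Q$ is a Galois-stable quotient of $\Delta_\XX$. After two preliminary lemmas, we construct in Section~\ref{sub:tower} a tower of curves from a quotient with $\beta_p(Q)>0$. In Section~\ref{sub:DM} we descend this tower to a Deligne-Mumford curve.

\subsection{Geometric subgroups and balanced embeddings}

\subsubsection{}
A curve with a single cusp has the same $H^1$ as its compactification, which explains the following normalization.

\begin{definition}
An open subgroup $U<Q$ is \emph{$p$-geometric} if there is a dominant morphism $f_U\colon\XX_U\to Y_U$ to a smooth curve of genus at least $2$, whose number of cusps is not $1$, such that $f_U^*H^1(Y_U)=H^1(U)$.
\end{definition}

\begin{lemma}\label{lem:unique}
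The pair $(Y_U,f_U)$ is unique up to a unique isomorphism. If it exists after extension of scalars from $\Kb$ to $\Qpb$ or to $\CC$, then it exists over $\Kb$.
\end{lemma}

\begin{proof}
For uniqueness, we may work over $\CC$ and on a finite étale cover of $\XX_U$ by a variety. The space $H^1(U)$ determines the mixed Hodge structure $f_U^*H^1(Y_U,\QQ)$, and hence the pullback of the space of logarithmic forms of $Y_U$. The construction of Section~\ref{subsub:FW} recovers from these forms a subfield of the function field of $Y_U$ that has the same genus. As this genus is at least $2$, it is the whole field. The cusps of $Y_U$ are the poles of these forms. This proves uniqueness.

If the pair exists over a larger algebraically closed field, then by uniqueness this space of forms is stable under the automorphisms of that field over $\Kb$. It is thus defined over $\Kb$, and so is $(Y_U,f_U)$.
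\end{proof}

In particular, if $U$ is $p$-geometric and normal in $Q$ (resp. in $\Pi_Q$), then the action of $Q$ (resp. the semilinear action of $\Pi_Q$) on $\XX_U$ descends to $Y_U$.

\subsubsection{}
Call an embedding $\iota\colon\Kb\to\Qpb$ \emph{admissible} if $\iota(K)$ lies in a finite extension of $\Qp$. Every embedding of $\overline{\QQ}$ extends to an admissible one, by sending a transcendence basis of $K$ to algebraically independent elements of $\Qp$. The following lemma is our only global input.

\begin{lemma}\label{lem:balanced}
Let $Z$ be a smooth proper curve over $\Kb$. Let $H\subset H^1(Z)$ be a subspace that is Galois-stable over some finite extension of $K$ over which $Z$ is defined. For $\iota$ admissible, let $w^\iota$ be the dimension of the space of forms attached to $H$ by the Hodge-Tate map at $\iota$. Then $w^\iota$ only depends on $\iota|_{\overline{\QQ}}$, and $2w^\iota\geq\dim H$ for some $\iota$.
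\end{lemma}

\begin{proof}
Let $J$ be the Jacobian of $Z$. By Faltings' theorems over finitely generated fields \cite{Fal84}, the representation $H^1(Z)$ is semisimple and its endomorphisms come from $\End(J)\otimes\Qp$. Thus $H$ is the image of an idempotent $\sum c_iu_i$, with $c_i\in\Qp$ and $u_i\in\End(J)$. Let $t_i\in\overline{\QQ}$ be the trace of $u_i$ on $H^0(Z,\Omega^1)$. By functoriality of the Hodge-Tate map for $J$, one has $w^\iota=\sum c_i\,\iota(t_i)$.

By Hodge theory, the real part of each complex conjugate of $t_i$ is half of the trace of $u_i$ on $H^1(Z)$. The average of $w^\iota$ over the embeddings of the number field $\QQ((t_i)_i)$ is thus $\frac12\dim H$.
\end{proof}

\subsection{Quotients with linear homology growth}\label{sub:tower}

\begin{theorem}\label{thm:tower}
Assume that $\beta_p(Q)>0$. Then all sufficiently small open normal subgroups of $Q$ are $p$-geometric, and for such subgroups the following hold.
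\begin{enumerate}
\item If $V\subset U$, then $Y_U=Y_V/U$, compatibly with $f_U$ and $f_V$.
\item The kernel $Q_0$ of the action of $Q$ on the tower $(Y_U)_U$ is finite, and the tower is branched over finitely many points of $Y=Y_U/Q$.
\item If $Y$ has type $(g,r)$, and if $e_y\in\{2,3,\dots,\infty\}$ denotes the order of an inertia group in $Q/Q_0$ at a branch point $y\in Y$, then
\[
\beta_p(Q)=\frac1{\Card(Q_0)}\Bigl(2g-2+r+\sum_y\bigl(1-\frac1{e_y}\bigr)\Bigr).
\]
\end{enumerate}
In particular, $\beta_p(Q)$ is rational and at least $1/(42\Card(Q_0))$.
\end{theorem}

Assertion (iii) follows from the previous ones by the Riemann-Hurwitz formula, and the last sentence is then the usual bound for hyperbolic signatures. Since $Q$ is topologically finitely generated, its open characteristic subgroups are cofinal. The proof only uses the following consequence of the hypothesis:
\begin{equation}\tag{$*$}\label{eq:star}
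\beta\coloneqq\liminf_{U\text{ characteristic}}\ \frac{b(U)}{[Q:U]}>0 .
\end{equation}
We treat the case of a curve $\XX=X$ in Sections~\ref{subsub:choice}--\ref{subsub:coh}, and the general case in Section~\ref{subsub:higher}.

\subsubsection{}\label{subsub:choice}
Let $\Delta_X$ be topologically generated by $m$ elements. Then $b(U)\leq m[Q:U]$ for all open $U$, so $\beta$ is finite. Consider the open characteristic subgroups $U$ such that
\[
b(U)\leq\tfrac{11}{10}\beta\,[Q:U],\qquad b(V)\geq\tfrac9{10}\beta\,[Q:V]\ \text{ for all }V\subset U\text{ open and characteristic in }Q.
\]
They are cofinal. By Lemma~\ref{lem:growth}, they satisfy $a(U)\geq\frac9{10}\beta[Q:U]$.

Apply Lemma~\ref{lem:balanced} to $H^1_!(U)\subset H^1(\Xb_U)$. Since $U$ is normal in $\Pi_Q$, the number $w^\iota$ is unchanged when $\iota$ is composed with an element of $G_K$. It thus only depends on the restriction of $\iota$ to the number field $K\cap\overline{\QQ}$. There are finitely many such restrictions. We can therefore fix one admissible $\iota$ such that $2w^\iota\geq\dim H^1_!(U)$ for all $U$ in a cofinal subset $\cS$ of the subgroups above.

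We extend scalars along $\iota$, which is harmless by Lemma~\ref{lem:unique}. For each open $U<Q$, Section~\ref{sec:local} applies to a model of $X_U$ over a finite extension of $\Qp$. It gives a $\Qpb$-space $W(U)$ of logarithmic forms on $X_U$. For $V$ open and normal in $U$, one has $H^1(U)=H^1(V)^U$ and thus $W(U)=W(V)^U$.

For $U\in\cS$, Eq.~\eqref{eq:rho} gives
\begin{equation}\label{eq:wlarge}
\dim W(U)\geq\tfrac12b(U)\geq\tfrac9{20}\beta\,[Q:U]>b(U)-a(U),
\end{equation}
so that Theorem~\ref{thm:degree} applies to $U$. The group $Q$ preserves $W(U)$, and hence acts on the curve $\Yb_{W(U)}$. Let $Q_U\supset U$ be the kernel of this action.

\begin{lemma}\label{lem:large}
The index $[Q_U:U]$ is bounded for $U\in\cS$. If $U\in\cS$ is small enough, then $\Yb_{W(U)}$ has genus at least $7$, is neither hyperelliptic nor trigonal, and has no point fixed by $Q$.
\end{lemma}

\begin{proof}
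The forms of $W(U)$ are $Q_U$-invariant, so $\dim W(U)\leq b(Q_U)\leq m[Q:Q_U]$. By Eq.~\eqref{eq:wlarge}, this gives $[Q_U:U]\leq20m/(9\beta)$.

Assume that one of the listed properties fails. Then every subgroup of $Q/Q_U$ is generated by an absolutely bounded number of elements. This is clear in genus $0$ and $1$, and it follows from Hurwitz's bound in genus $2$ to $6$. A hyperelliptic or trigonal curve of genus at least $7$ has a unique pencil of minimal degree, so $Q/Q_U$ maps to $\mathrm{PGL}_2$ with a kernel of order at most $3$. If there is a fixed point, then $Q/Q_U$ is cyclic.

In all these cases, every subgroup of $Q/U$ is generated by at most $m'$ elements, where $m'$ does not depend on $U$. By \eqref{eq:star}, some open subgroup $U_1$ surjects onto $(\ZZ/p)^{m'+1}$. These cases thus cannot occur when $U$ lies in the kernel of this surjection.
\end{proof}

We discard from $\cS$ the subgroups that are not small enough for Lemma~\ref{lem:large}.

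\subsubsection{}
The degree bound now determines the linear system.

\begin{lemma}\label{lem:clifford}
Let $U\in\cS$, let $\Yb=\Yb_{W(U)}$, and let $D\subset\Yb$ be the set of poles of the forms of $W(U)$. Then $W(U)=H^0(\Yb,\Omega^1(D))$. Moreover, $\dim H^1(\Yb\setminus D)-b(U)$ is $0$ or $1$, and it is $0$ if $D\neq\emptyset$.
\end{lemma}

\begin{proof}
The forms of $W=W(U)$ have at most simple poles on $\Yb$, since this holds on $\Xb_U$. Let $g$ be the genus of $\Yb$. Let $w$, $w_!$, $b$, $b_!$ be the dimensions of $W$, $W_!$, $H^1(U)$, $H^1_!(U)$, and put $\rho=w-w_!=b-b_!$. By the choice of $\iota$, one has $b_!\leq2w_!$. By the residue theorem, $\deg D-\rho$ is at least $1$ if $D\neq\emptyset$, and it is $0$ otherwise.

Let $B$ be the base divisor of $W\subset H^0(\Yb,\Omega^1(D))$, and put $L=\Omega^1(-B)$. Since $B$ is disjoint from $D$, one has $W_!\subset H^0(L)$. Also $d(W)=\deg L+\deg D$, so Theorem~\ref{thm:degree} reads
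\begin{equation}\label{eq:cliff}
\deg L+(\deg D-\rho)\leq b_!-1\leq2w_!-1\leq2h^0(L)-1.
\end{equation}

Assume that $w_!\leq1$. Then $b\leq w+1$, so $d(W)\leq w$. Imposing $w-2$ points on the system $W$ gives a pencil of degree at most $2$, contrary to Lemma~\ref{lem:large}. Thus $h^0(L)\geq2$.

Assume that $h^1(L)\geq2$. Then by Eq.~\eqref{eq:cliff} the curve $\Yb$ has Clifford index at most $1$. Such a curve is hyperelliptic, trigonal or a smooth plane quintic -- see \cite{ELMS89} Introduction. A smooth plane quintic has genus $6$, so this again contradicts Lemma~\ref{lem:large}.

Hence $h^1(L)=h^0(B)=1$, and $h^0(L)=g-\deg B$ by the Riemann-Roch theorem. Now Eq.~\eqref{eq:cliff} gives $\deg B\leq1$. As $B$ is $Q$-stable and $Q$ has no fixed point, $B=0$, and Eq.~\eqref{eq:cliff} becomes
\[
2g-1+(\deg D-\rho)\leq b_!\leq2w_!\leq2g .
\]
Thus $w_!=g$. If $D\neq\emptyset$, then $\rho=\deg D-1$ and $b_!=2g$. If $D=\emptyset$, then $b\in\{2g-1,2g\}$.
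\end{proof}

\subsubsection{}
We next assemble these curves into a tower. Let $F_\infty$ be the directed union of the fields $F_{W(U)}$ for $U\in\cS$. The group $Q$ acts on $F_\infty$, and by Lemma~\ref{lem:large} the kernel $Q_0=\bigcap_UQ_U$ is finite.

For any open normal subgroup $U$, let $\Yb_U$ be the proper curve with function field $F_\infty^U\subset\Qpb(X_U)$. For $V\in\cS$ small enough one has $\Yb_U=\Yb_{W(V)}/U$. Taking $U$-invariants in Lemma~\ref{lem:clifford} for $V$ gives
\[
W(U)=H^0(\Yb_U,\Omega^1(D_U)),
\]
where $D_U$ is the set of poles of $W(U)$ on $\Yb_U$. Put $Y_U=\Yb_U\setminus D_U$. The forms of $W(U)$ are regular on $X_U$, so we obtain a dominant morphism $f_U\colon X_U\to Y_U$. For $U\in\cS$, the curves $\Yb_U$ and $\Yb_{W(U)}$ have the same genus and hence coincide. In particular, $Y_U$ has genus at least $2$ for all small $U$, and it never has exactly one cusp.

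The set $D_U$ is $Q$-stable. Its image in $\Yb_Q$ increases as $U$ shrinks, and lies in the image of the cusps of $X$. For all small $U$, the set $D_U$ is thus the preimage of a fixed finite subset of $\Yb_Q$, which proves (i). The covers $X_U\to X$ are étale. The tower is thus unramified over every point of $\Yb_Q$ that has a preimage in $X$ at which $X\to\Yb_Q$ is étale, which proves (ii).

\subsubsection{}\label{subsub:coh}
The following lemma completes the proof for curves.

\begin{lemma}\label{lem:coh}
For all small open normal $U$, one has $H^1(U)=f_U^*H^1(Y_U)$.
\end{lemma}

\begin{proof}
We may assume that $U\cap Q_0=1$. Then $U$ is the Galois group of the tower over $Y_U$. A class $\eta\in H^1(U)$ is thus the pullback of a class $\eta'$ on the complement of the branch points in $Y_U$. Let $y\in Y_U$ be a branch point, and let $x\in\Xb_U$ lie above it. The form $\HT(\eta)\in W(U)\otimes\Cp$ has no pole at $x$, so $\eta$ vanishes on the inertia at $x$. Hence $\eta'$ vanishes on the inertia at $y$. This proves that $H^1(U)\subset f_U^*H^1(Y_U)$.

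Let $P(U)$ be the cokernel of this inclusion. One has $P(U)=P(V)^U$ for $V\subset U$, so $\dim P(U)\leq1$ by Lemma~\ref{lem:clifford}. Assume that $P(U)\neq0$. After shrinking $U$, we may assume that $U\in\cS$. Then $Y_U$ is proper by the same lemma, and $U$ acts trivially on $P(V)=P(U)$ for all $V\subset U$.

Let $T$ and $\Lambda$ be attached to $U$ as in Section~\ref{sub:alex}. By the first paragraph, $T$ is a quotient of $\Delta_{Y_U}$, and the covers of $Y_U$ with group $T/p^jT$ belong to the tower. Let $\chi\neq1$ be a character of finite order of $T$. Since $\chi$ does not occur in any $P(V)$, every $\chi$-valued cocycle of $\Delta_{Y_U}$ pulls back to a cocycle of $\Delta_{X_U}$ that factors through $U$.

As $P(U)\neq0$, some element of $\ker(\Delta_{X_U}\to U)$ has an image $n\in\Delta_{Y_U}$ that is non-zero in $H_1(Y_U,\Qp)$. All the cocycles above vanish at $n$. In other words, the element $\xi(n)$ of
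\[
E'=\Lambda\otimes_{\Zp[[\Delta_{Y_U}]]}I_{\Delta_{Y_U}}
\]
vanishes in the fiber of $E'$ at every non-trivial character of finite order. If $\alpha_i,\alpha_i'$ are standard generators of $\Delta_{Y_U}$, then $E'$ is the quotient of a free module by the single vector with coordinates $1-[\alpha_i']$ and $[\alpha_i]-1$. These coordinates generate the ideal $I$, which has height $b(U)\geq2$. They thus have no common factor, and $E'$ is torsion-free. So $E'$ embeds into a free module, and Lemma~\ref{lem:growth} gives $\xi(n)=0$. But the class of $\xi(n)$ in $E'/IE'=H_1(Y_U,\Zp)$ is that of $n$, a contradiction.
\end{proof}

\subsubsection{}\label{subsub:higher}
It remains to pass from curves to uniformizable stacks.

\begin{proof}[End of the proof of Theorem~\ref{thm:tower}]
Let first $\XX=X$ be a quasi-projective variety of dimension at least $2$, and embed $\Kb$ into $\CC$. Call a smooth connected curve $Z\subset X_\CC$ a \emph{Lefschetz curve} if $\Delta_Z\to\Delta_X$ is surjective. There are Lefschetz curves through any finite set of points with prescribed tangent directions. Indeed, one can take smooth complete intersections of large degree that are transversal to the boundary of a normal crossings compactification -- see \cite{EK16} Theorem~1.1. A Lefschetz curve is defined over a finitely generated field, over which $Q$ is a Galois-stable quotient of $\Delta_Z$. The theorem thus holds for it. Note that $H^1(X_U)\to H^1(Z_U)$ is injective.

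Fix a Lefschetz curve $Z$, with its tower $(Y_U)$. It suffices to extend $Z_U\to Y_U$ to $X_U$ for small $U$. The mixed Hodge structure $H=H^1(Y_U,\QQ)\subset H^1(Z_U,\QQ)$ lies in $H^1(X_U,\QQ)$, because $H\otimes\Qp=H^1(U)$. It thus corresponds to a morphism $\alpha\colon X_U\to A$ to a semi-abelian quotient of the Albanese variety, and $F^1H$ is the pullback of the space of invariant forms on $A$ -- see \cite{Del74} \S~10.1.

Assume that $\dim\alpha(X_U)\geq2$, and take $\omega,\omega'\in F^1H$ with $\omega\wedge\omega'\neq0$. Choose $b(U)$ points $x_i\in X_U(\CC)$ at which $\omega\wedge\omega'$ does not vanish, with distinct images in $X$, and such that no difference $\alpha(x_i)-\alpha(x_j)$ with $i\neq j$ is torsion. Choose a Lefschetz curve $Z'$ such that $Z'_U$ passes through each $x_i$ in a direction that is killed by $\omega$ and not by $\omega'$.

The theorem for $Z'$ gives a morphism $Z_V'\to Y_V'$ for small $V\subset U$. Its quotient by $U$ is a morphism $Z'_U\to Y'$ with $H^1(Y',\QQ)=H$. The restrictions of $\omega$ and $\omega'$ thus descend to non-zero logarithmic forms on $Y'$. Since $\omega'$ does not vanish at $x_i$, the morphism $Z_U'\to Y'$ is étale there, and $\omega$ vanishes at the image of $x_i$. These images are distinct, because $\alpha|_{Z'_U}$ factors through $Y'$ after an isogeny of $A$. But a non-zero logarithmic form on $Y'$ has at most $\dim H^1(Y')-1=b(U)-1$ zeros. This is a contradiction.

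Therefore $\alpha$ factors through a dominant morphism $X_U\to Y^\sharp$ to a smooth curve, to which the forms of $F^1H$ descend. By Section~\ref{subsub:FW}, one has $\CC(Y_U)\subset\CC(Y^\sharp)$ inside $\CC(Z_U)$. We obtain a morphism $f_U\colon X_U\to Y^\sharp\to\Yb_U$ that extends $Z_U\to Y_U$. It avoids the cusps, since the forms of $F^1H$ are regular on $X_U$. Restriction to $Z_U$ shows that $f_U^*H^1(Y_U)=H^1(U)$. The compatibilities, and the descent to $\Kb$, follow from Lemma~\ref{lem:unique}.

\medskip

For a general $\XX$, choose a connected finite étale Galois cover $X\to\XX_{\Kb}$ by a quasi-projective variety. The image $Q'$ of $\Delta_X$ is open and normal in $Q$. It is Galois-stable over a finite extension of $K$, and it satisfies \eqref{eq:star} because its characteristic subgroups are normal in $Q$. For $U\subset Q'$ small and normal in $Q$, we thus have a morphism $X_U\to Y_U$. The Galois group of $X_U\to\XX_U$ acts trivially on $H^1(U)$. By Lemma~\ref{lem:unique} it acts on $Y_U$, and this action is trivial on $H^1(Y_U)$. As $Y_U$ has genus at least $2$, the action is trivial. Hence the morphism descends to $\XX_U$, and assertions (i) and (ii) for $Q$ follow from those for $Q'$.
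\end{proof}

\subsection{The Deligne-Mumford curve of a Fenchel quotient}\label{sub:DM}

\subsubsection{}
Let $\cC$ be a non-trivial class of finite groups that is closed under subgroups, quotients and extensions, such as the class of all finite groups, of solvable groups, or of $p$-groups. By a \emph{pro-$\cC$ surface group} we mean the maximal pro-$\cC$ quotient of the geometric fundamental group of a hyperbolic curve, which may be proper or affine. Its open subgroups are again pro-$\cC$ surface groups. We write $\Delta_\YY^\cC$ for the maximal pro-$\cC$ quotient of $\Delta_\YY$, and $\Pi_\YY^{\Delta-\cC}$ for the corresponding quotient of $\Pi_\YY$.

\begin{theorem}\label{thm:DM}
Assume that $Q$ is a pro-$\cC$ group that has an open pro-$\cC$ surface subgroup. Then there are a hyperbolic Deligne-Mumford curve $\YY$ over $K$, whose stack inertia groups inject into $\Delta_\YY^\cC$, and a dominant morphism $f\colon\XX\to\YY$, such that $\Pi_\XX\to\Pi_\YY^{\Delta-\cC}$ induces an isomorphism
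\[
\Pi_Q\xrightarrow{\ \sim\ }\Pi_\YY^{\Delta-\cC}.
\]
The pair $(\YY,f)$ is unique up to isomorphism.
\end{theorem}

\begin{proof}
Choose a prime $p$ with $\ZZ/p\in\cC$. Put $\nu=1$ if the given surface subgroup is free, and $\nu=2$ otherwise. For open subgroups $V\subset U$ of it, with $n=[U:V]$, one has
\begin{equation}\label{eq:euler}
b(V)-\nu=n\,(b(U)-\nu)>0 .
\end{equation}
Thus $\beta_p(Q)>0$, and Theorem~\ref{thm:tower} applies. Fix a small open characteristic subgroup $U$ of $Q$ that lies in the surface subgroup and meets $Q_0$ trivially.

\medskip

We first show that the tower is étale over $Y_U$. Put $\nu'=1$ if $Y_U$ is affine, and $\nu'=2$ otherwise. Let $V\subset U$ be open and normal in $Q$, and small enough for $U/V$ not to be cyclic. Let $R=\sum(1-1/e)$, where $e$ runs over the ramification indices at the branch points of the Galois cover $Y_V\to Y_U$. The Riemann-Hurwitz formula gives $b(V)-\nu'=n(b(U)-\nu'+R)$. With Eq.~\eqref{eq:euler}, this yields
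\[
R=\bigl(1-\tfrac1n\bigr)(\nu'-\nu).
\]
If $R\neq0$, then $R=1-1/n<1$. There is then a single branch point, it is totally ramified, and $U/V$ is cyclic, which we excluded. Hence $R=0$ and $\nu=\nu'$.

The tower thus defines a surjection $\Delta_{Y_U}^\cC\to U$. These two groups are abstractly isomorphic, since they are pro-$\cC$ surface groups with the same $\nu$ and the same first Betti number. A topologically finitely generated profinite group is Hopfian, so
\begin{equation}\label{eq:iso}
\Delta_{Y_U}^\cC\xrightarrow{\ \sim\ }U .
\end{equation}

\medskip

We now descend to $K$. Let $P$ be an open normal subgroup of $\Pi_Q$ with $V=P\cap Q\subset U$. Write $P/V=G_L$, and let $\XX_P\to\XX$ be the corresponding Galois cover. By Lemma~\ref{lem:unique} and Galois descent, $f_V$ descends to a $\Pi_Q/P$-equivariant morphism $\XX_P\to Y_P$, where $Y_P$ is a curve over $L$. We define
\[
f\colon\XX=[\XX_P/(\Pi_Q/P)]\longrightarrow\YY\coloneqq[Y_P/(\Pi_Q/P)].
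\]
This does not depend on $P$, because the tower is étale over $Y_U$. One has $\YY_{\Kb}=[Y_U/(Q/U)]$, so $\YY$ is a hyperbolic Deligne-Mumford curve over $K$.

The curves $Y_P$ form a connected pro-étale $\Pi_Q$-torsor over $\YY$, whose pullback to $\XX$ is $(\XX_P)_P$. Hence $\Pi_\XX\to\Pi_Q$ factors through a surjection $\Pi_\YY\to\Pi_Q$. By Eq.~\eqref{eq:iso}, its kernel is $\ker(\Delta_{Y_U}\to\Delta_{Y_U}^\cC)$. As $Q/U\in\cC$, this is also $\ker(\Delta_\YY\to\Delta_\YY^\cC)$, which gives the stated isomorphism. The stack inertia groups of $\YY$ inject into $Q/U$, and thus into $\Delta_\YY^\cC$.

\medskip

Let $(\YY',f')$ be a second pair. For small characteristic $U$, the cover $\YY'_U$ is a scheme, by the condition on the inertia groups. For $U$ small enough it has genus at least $2$ and does not have exactly one cusp, as in any pro-$\cC$ tower over a hyperbolic curve. Its $H^1$ pulls back to $H^1(U)$. Lemma~\ref{lem:unique} thus gives a $\Pi_Q$-equivariant isomorphism $\YY'_U\simeq Y_U$ under $\XX_U$, and hence an isomorphism $(\YY',f')\simeq(\YY,f)$.
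\end{proof}

For $\cC$ the class of all finite groups, this gives the first part of Theorem~\ref{thm:A}. Indeed, a hyperbolic profinite $F$-group has an open surface subgroup by the Fenchel-Nielsen theorem -- see \cite{CPY26} \S~2.1.2. The condition on the inertia groups is automatic, because hyperbolic Deligne-Mumford curves are uniformizable -- see \cite{BN06} \S~7 and \cite{CPY26} \S~3.2.3. The stack inertia groups of $\YY$ are finite subgroups of $Q$, so $\YY$ is a scheme if $Q$ is torsion-free. The generic inertia group is a finite normal subgroup of $Q$, so it is trivial if $Q$ is an $F$-group, by the slimness property of \cite{CPY26} \S~2.3.4.

\subsubsection{}
We record the consequences announced in the introduction.

\begin{corollary}\label{cor:image}
Let $1\to\Delta\to\Pi\to G_K\to1$ be an exact sequence of profinite groups, where $\Delta$ has an open subgroup that is a hyperbolic profinite $F$-group. The following are equivalent:
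\begin{enumerate}
\item $\Pi$ is isomorphic over $G_K$ to the fundamental group of a hyperbolic Deligne-Mumford curve over $K$;
\item there is a surjection $\Pi_X\to\Pi$ over $G_K$ for some smooth geometrically connected quasi-projective variety $X$ over $K$.
\end{enumerate}
\end{corollary}

\begin{proof}
Theorem~\ref{thm:DM} shows that (ii) implies (i). Conversely, write the curve as $\YY=[Y/\Gamma]$ with $Y$ a quasi-projective scheme and $\Gamma$ a finite group. Let $S$ be the free locus in a faithful representation of $\Gamma$ over $K$. Then $X=(Y\times S)/\Gamma$ is smooth and quasi-projective. The morphism $X\to\YY$ is smooth and surjective with geometrically connected fibers, so $\Pi_X\to\Pi_\YY$ is surjective.
\end{proof}

\begin{corollary}\label{cor:free}
If $\XX$ is proper, then no Galois-stable quotient of $\Delta_\XX$ is a free pro-$\cC$ group of rank at least $2$.
\end{corollary}

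\begin{proof}
In the proof of Theorem~\ref{thm:DM} we would have $\nu'=\nu=1$. The proper stack $\XX_U$ would then dominate an affine curve.
\end{proof}

For pro-$p$ quotients, the structure of $Q$ is a conclusion and no longer a hypothesis.

\begin{corollary}\label{cor:prop}
Let $Q$ be a Galois-stable pro-$p$ quotient of $\Delta_\XX$. Assume that $\beta_p(Q)>0$, which holds if $Q$ has a pro-$p$ presentation with $m$ generators and at most $m-2$ relations. Then $Q$ has an open pro-$p$ surface subgroup. It is thus the maximal pro-$p$ quotient of $\Delta_\YY$ for a morphism $\XX\to\YY$ as in Theorem~\ref{thm:DM}.
\end{corollary}

\begin{proof}
Given such a presentation, an open subgroup $U$ of index $n$ satisfies $b(U)\geq n(m-1)+1-n(m-2)>n$ by the Reidemeister-Schreier method. So $\beta_p(Q)\geq1$ in this case.

Apply Theorem~\ref{thm:tower}. Take $U$ so small that it meets $Q_0$ trivially, and that its image in $Q/Q_0$ meets the finite inertia groups trivially. For $V\subset U$, let $Y_V^\circ\subset Y_V$ be the complement of the points whose inertia group is infinite, and so isomorphic to $\Zp$. The tower is étale over $Y_U^\circ$, so $U$ is a quotient of the maximal pro-$p$ quotient of $\Delta_{Y_U^\circ}$.

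To see that the two are equal, we show that every étale $\ZZ/p$-cover of some $Y_V^\circ$ is split by the tower. By Abhyankar's lemma, after shrinking $V$ the cover extends to an étale cover of $Y_V$. Since $H_1(Y_V,\Zp)$ is torsion-free, its class lifts to some $\eta\in H^1(Y_V,\Zp)$. As $V$ is $p$-geometric, $f_V^*\eta$ is a homomorphism $V\to\Qp$. The class that this homomorphism defines on $Y_V^\circ$ has the same pullback by $f_V$ as $\eta$, so it is equal to $\eta$. Thus $\eta$ factors through $V$, and the cover is split by the tower.
\end{proof}

\subsubsection{}\label{subsub:limits}
We end with two examples that delimit Theorem~\ref{thm:DM}.

\begin{remark}\mbox{}
\begin{enumerate}
\item \emph{Hyperbolicity is needed.} Let $A$ be an elliptic curve over $K$ without complex multiplication, and let $\lambda\in\widehat{\ZZ}\setminus\ZZ$. The map $(x,y)\mapsto x+\lambda y$ defines a Galois-stable quotient of $\Delta_{A\times A}$ that is isomorphic to $\widehat{\ZZ}^2$. It is not induced by a morphism to a curve, since its kernel is not the Tate module of an abelian subvariety.
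\item \emph{The base field cannot be $p$-adic.} Let $X$ be a split Mumford curve of genus at least $2$ over a finite extension of $\Qp$. The profinite completion of its Schottky group is a Galois-stable free quotient of $\Delta_X$, in contrast with Corollary~\ref{cor:free}. For this quotient $W=0$, so it is the conclusion of Lemma~\ref{lem:balanced} that fails.
\end{enumerate}
\end{remark}

\begin{thebibliography}{HLPSV25}

\bibitem[Ara97]{Ara97} D.~Arapura, \emph{Geometry of cohomology support loci for local systems I}, J. Algebraic Geom. 6 (1997), 563--597.

\bibitem[Bea91]{Bea91} A.~Beauville, Appendix to F.~Catanese, \emph{Moduli and classification of irregular Kähler manifolds (and algebraic varieties) with Albanese general type fibrations}, Invent. Math. 104 (1991), 263--289.

\bibitem[BN06]{BN06} K.~Behrend and B.~Noohi, \emph{Uniformization of Deligne-Mumford curves}, J. Reine Angew. Math. 599 (2006), 111--153.

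\bibitem[BK90]{BK90} S.~Bloch and K.~Kato, \emph{$L$-functions and Tamagawa numbers of motives}, The Grothendieck Festschrift I, Progr. Math. 86, Birkhäuser, 1990, 333--400.

\bibitem[Cat25]{Cat25} F.~Catanese, with an appendix by P.~Zalesskii, \emph{Irrational pencils, and characterization of varieties isogenous to a product, via the profinite completion of the fundamental group}, arXiv:2512.18798.

\bibitem[CPY26]{CPY26} B.~Collas, S.~Philip and N.~Yamaguchi, \emph{Anabelian geometry for Deligne-Mumford curves}, arXiv preprint, May 2026.

\bibitem[Del74]{Del74} P.~Deligne, \emph{Théorie de Hodge III}, Publ. Math. IHÉS 44 (1974), 5--77.

\bibitem[DLLZ23]{DLLZ23} H.~Diao, K.-W.~Lan, R.~Liu and X.~Zhu, \emph{Logarithmic Riemann-Hilbert correspondences for rigid varieties}, J. Amer. Math. Soc. 36 (2023), 483--562.

\bibitem[vDdB21]{vDdB21} R.~van Dobben de Bruyn, \emph{A variety that cannot be dominated by one that lifts}, Duke Math. J. 170 (2021), 1251--1289.

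\bibitem[ELMS89]{ELMS89} D.~Eisenbud, H.~Lange, G.~Martens and F.-O.~Schreyer, \emph{The Clifford dimension of a projective curve}, Compositio Math. 72 (1989), 173--204.

\bibitem[EK16]{EK16} H.~Esnault and L.~Kindler, \emph{Lefschetz theorems for tamely ramified coverings}, Proc. Amer. Math. Soc. 144 (2016), 5071--5080.

\bibitem[Fal84]{Fal84} G.~Faltings, \emph{Complements to Mordell}, Rational points (Bonn, 1983/84), Aspects Math. E6, Vieweg, 1984, 203--227.

\bibitem[Fal05]{Fal05} G.~Faltings, \emph{A $p$-adic Simpson correspondence}, Adv. Math. 198 (2005), 847--862.

\bibitem[Fon82]{Fon82} J.-M.~Fontaine, \emph{Formes différentielles et modules de Tate des variétés abéliennes sur les corps locaux}, Invent. Math. 65 (1982), 379--409.

\bibitem[GL87]{GL87} M.~Green and R.~Lazarsfeld, \emph{Deformation theory, generic vanishing theorems, and some conjectures of Enriques, Catanese and Beauville}, Invent. Math. 90 (1987), 389--407.

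\bibitem[Gro89]{Gro89} M.~Gromov, \emph{Sur le groupe fondamental d'une variété kählérienne}, C. R. Acad. Sci. Paris Sér. I 308 (1989), 67--70.

\bibitem[HLPSV25]{HLPSV25} S.~Hughes, C.~Llosa Isenrich, P.~Py, M.~Stover and S.~Vidussi, \emph{Profinite rigidity of Kähler groups: Riemann surfaces and subdirect products}, arXiv:2501.13761.

\bibitem[Lüc94]{Luc94} W.~Lück, \emph{Approximating $L^2$-invariants by their finite-dimensional analogues}, Geom. Funct. Anal. 4 (1994), 455--481.

\bibitem[Moc99]{Moc99} S.~Mochizuki, \emph{The local pro-$p$ anabelian geometry of curves}, Invent. Math. 138 (1999), 319--423.

\bibitem[Nak90]{Nak90} H.~Nakamura, \emph{Galois rigidity of the étale fundamental groups of punctured projective lines}, J. Reine Angew. Math. 411 (1990), 205--216.

\bibitem[Pan22]{Pan22} L.~Pan, \emph{On locally analytic vectors of the completed cohomology of modular curves}, Forum Math. Pi 10 (2022), e7.

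\bibitem[RC22]{RC22} J.~E.~Rodríguez Camargo, \emph{Geometric Sen theory over rigid analytic spaces}, arXiv:2205.02016.

\bibitem[Siu87]{Siu87} Y.-T.~Siu, \emph{Strong rigidity for Kähler manifolds and the construction of bounded holomorphic functions}, Discrete groups in geometry and analysis, Progr. Math. 67, Birkhäuser, 1987, 124--151.

\bibitem[Tam97]{Tam97} A.~Tamagawa, \emph{The Grothendieck conjecture for affine curves}, Compositio Math. 109 (1997), 135--194.

\bibitem[Tat67]{Tat67} J.~Tate, \emph{$p$-divisible groups}, Proc. Conf. Local Fields (Driebergen, 1966), Springer, 1967, 158--183.

\bibitem[Yam26]{Yam26} N.~Yamaguchi, \emph{Metabelian geometry of hyperbolic curves I}, arXiv:2612.06709.

\end{thebibliography}

\end{document}
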